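\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Positive curvature with a lower volume bound]{Moduli of Positively Curved Metrics with a Lower Volume Bound}
\author{Claude}
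\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension $n\geq5$, closed manifolds with $\sec\geq1$ and volume at least $v$ fall into finitely many diffeomorphism types. We show that the metrics need not fall into finitely many deformation classes. For every $k\geq3$ the sphere $S^{4k-1}$ carries a noncollapsed sequence of metrics with $\sec>1$ that lie in pairwise different components of the moduli space of positive scalar curvature metrics. Applied to examples of Galaz-Garc\'ia, the same construction gives exotic spheres of arbitrarily large dimension with $\sec>1$ whose volume is at least a fixed fraction of the volume of the unit sphere.
\end{abstract}

\maketitle

One way to measure how restrictive a curvature condition is, is to count the components of the moduli space $\MM$ of metrics which satisfy it, where two metrics are identified if they are isometric. Another is to count the manifolds which carry such metrics. For lower bounds on sectional curvature, the second count can be infinite only because of collapse. Grove, Petersen and Wu \cite{GPW} proved that for $n\geq5$ and $v>0$, only finitely many closed smooth $n$-manifolds have a metric with $\sec\geq1$ and $\vol\geq v$. We show that the first count behaves differently.

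Components of $\MM_{\scal>0}$ are detected in dimension $4k-1$ by the $s$ invariant of Kreck and Stolz \cite{KS}. Their examples include 7-manifolds for which $\MM_{\sec>0}$ is disconnected, and others for which $\MM_{\sec\geq0}$ has infinitely many components. Examples of the second kind were found in all dimensions $4k-1\geq7$ in \cite{DKT}. Goodman \cite{Go} found them among several families of 7-dimensional sphere bundles, including $S^7$, and the case of $S^3$ bundles over $S^4$ is also due to Dessai \cite{De}. Wraith \cite{W} treated $\MM_{\Ric>0}$ for spheres. In the sectional curvature examples, new components are reached by letting an Euler class or the slope of a circle grow, and the constructions give no lower bound on the volume.

Positive curvature itself has recently become more flexible. He, Liu and Yau \cite{HLY} constructed it on all homotopy 7-spheres, and their method applies to the \emph{star spheres} recalled in Section 1. Galaz-Garc\'ia \cite{G1,G2} found exotic star spheres in infinitely many dimensions. Galaz-Garc\'ia, Qian, Tadman and Tuschmann \cite{GQTT} showed that the twisting which defines such a sphere can be concentrated at a cone point, and so disproved diffeomorphism stability. In their construction the cone becomes sharper each time the twisting is repeated. It therefore gives a common volume bound for finitely many twists at a time.

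We concentrate the twisting along a sphere of cone points instead, and show that it can then be repeated indefinitely without changing the cone. For $0<\eta<1$ let $X^{j,m}_\eta$ be the spherical join of the unit sphere $S^j$ with the $m$-sphere of radius $\eta$. It has the metric
\[
d\theta^2+\cos^2\theta\,g_{S^j}+\eta^2\sin^2\theta\,g_{S^m},\qquad 0\leq\theta\leq\pi/2 .
\]
This is an Alexandrov space of curvature $\geq1$ and dimension $n=j+m+1$. It is singular along $S^j=\{\theta=0\}$, and its volume is $\eta^m\vol(S^n)$. Throughout, $\vol(S^n)$ refers to the unit sphere.

\begin{main}\label{A}
For every $k\geq3$ there are $v>0$ and metrics $g_1,g_2,\dots$ on $S^{4k-1}$ with
\[
\sec(g_i)>1\qquad\text{and}\qquad\vol(g_i)\geq v
\]
which lie in pairwise different components of $\MM_{\scal>0}(S^{4k-1})$. They converge in the Gromov--Hausdorff sense to $X^{2,4k-4}_\eta$ for some $\eta>0$.
\end{main}

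The $g_i$ then also lie in different components of $\MM_{\sec>0}$, $\MM_{\sec\geq0}$ and $\MM_{\Ric>0}$. Thus every Gromov--Hausdorff neighborhood of a single noncollapsed limit meets infinitely many components of each of these spaces. The main point is the uniformity of $v$. Without it, infinitely many components can be obtained by applying Lemma \ref{sym} below to invariant metrics on the spheres of \cite{G1}.

The cone in our construction is also independent of the dimension of the singular sphere. This has a second consequence.

\begin{main}\label{B}
There is a constant $v>0$ such that in every dimension $n=40+144t$, $t\geq1$, some exotic sphere $\Sigma^n$ has a metric with
\[
\sec>1\qquad\text{and}\qquad\vol(\Sigma^n)\geq v\cdot\vol(S^n).
\]
A sequence of such metrics converges to $X^{n-8,7}_\eta$, where $\eta$ does not depend on $n$.
\end{main}

Otsu, Shiohama and Yamaguchi \cite{OSY} showed that a manifold with $\sec\geq1$ is diffeomorphic to $S^n$ if the ratio of its volume to $\vol(S^n)$ is close enough to $1$. By Theorem \ref{B} the optimal threshold does not tend to zero as $n\to\infty$, even among manifolds homeomorphic to spheres. For comparison, the ratio is exponentially small for the complex and quaternionic projective spaces, and it is $c^{n-1}$ with $c=c(n)$ small for the suspensions in \cite{GQTT}.

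\begin{cor*}
For $n=40+144t$, $t\geq1$, some exotic $n$-sphere has a metric with $\sec>1$ and $n-6$ points at pairwise distances greater than $\pi/2$.
\end{cor*}

By a theorem of Grove and Wilhelm \cite{GW}, the presence of $n-4$ such points forces the standard smooth structure. In these dimensions their theorem can therefore be improved by at most one point.

Both theorems rest on the following result. For a smooth family of diffeomorphisms $\sigma_y$ of $S^m$, $y\in S^j$, we write
\[
\Sigma(\sigma)=(S^j\times D^{m+1})\cup(D^{j+1}\times S^m),
\]
where $(y,x)$ in the first boundary is identified with $(y,\sigma_y(x))$ in the second.

\begin{main}\label{C}
Let $K$ be a compact manifold, possibly with boundary, and let $m\geq2$. Let $\sigma_z$, $z\in K$, be a smooth family of diffeomorphisms of $S^m$. Suppose there is a smooth family of metrics $g_{z,t}$, $(z,t)\in K\times[0,1]$, with
\[
\sec(g_{z,t})>0,\qquad g_{z,0}=g_{S^m},\qquad g_{z,1}=\sigma_z^*g_{S^m}.
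\]
Then there is $\eta>0$ with the following property. For every $j\geq1$ and every smooth map $\delta:S^j\to K$, the manifold $\Sigma(\sigma\circ\delta)$ has a sequence of metrics with $\sec>1$ and $\vol\geq\frac12\eta^m\vol(S^{j+m+1})$ which converges to $X_\eta^{j,m}$. If a closed subgroup of $O(m+1)$ commutes with all $\sigma_z$ and preserves all $g_{z,t}$, then it preserves these metrics.
\end{main}

\smallskip
The proofs go as follows. Each path $g_{z,t}$ gives a positively curved disc, and by compactness of $K$ all these discs fit into the tip of one cone. We place the disc belonging to $\delta(y)$ over the point $y\in S^j$. The derivatives of $\delta$ create negative curvature on planes with one direction along $S^j$ and one along the disc, and there is no bound on it as $\delta$ varies. We cancel it by making the metric of $S^j$ strongly concave in the disc directions. When the discs are small this hardly changes the metric, and it does not change the cone at all. For star spheres the required paths are given by Theorem \ref{twist}. To prove Theorem \ref{A} we let $\delta$ be a self-map of $S^2$ of degree $N$. The metrics are invariant under $S^3$, which lets us compute the $s$ invariant from the action alone, and it is a nonzero multiple of $N$. To prove Theorem \ref{B} we observe that the spheres of \cite{G2} all come from a single compact parameter space.

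Several ingredients are adapted from earlier work. Lemma \ref{disc} and Theorem \ref{twist} are versions with parameters of Lemma 4.1 and Proposition 3.3 of \cite{GQTT}, the latter being based on the method of \cite{HLY}. We prove the versions we need. Making curvature large along a submanifold by a $C^1$-small change is in the spirit of Gromov's local flexibility, see \cite{BH}. The coboundary and the power series in Section 3 were used in \cite{G1} to compute the Eells--Kuiper invariant, extending work of Deng--Hu--Zhang and Chen--Deng--Zhang cited there.

The fact that the spheres in Theorem \ref{B} are exotic is quoted from the preprint \cite{G2}, whose proof is computer assisted. Theorems \ref{A} and \ref{C} do not depend on it. We do not know whether Theorem \ref{A} holds in dimension 7, see Remark \ref{rems}.

\section{Preliminaries}

Let $\hat A_k$ and $L_k$ be the Hirzebruch polynomials and put
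\[
a_k=\frac1{2^{2k+1}(2^{2k-1}-1)}.
\]
The top Pontryagin class $p_k$ cancels in $\hat A_k+a_kL_k$. If the boundary of a compact $4k$-manifold $W$ is a homotopy sphere, then $p_1,\dots,p_{k-1}$ lift uniquely to $H^*(W,\partial W;\Q)$. So $\hat A_k+a_kL_k$ can be evaluated on $[W,\partial W]$.

\begin{thm}[\cite{KS}]\label{ks}
Let $\Sigma$ be a homotopy sphere of dimension $4k-1\geq7$. Each metric $g$ of positive scalar curvature on $\Sigma$ has an invariant $s(\Sigma,g)\in\Q$, and $|s|$ is constant on the components of $\MM_{\scal>0}(\Sigma)$. Suppose that $\Sigma$ bounds a compact spin manifold $W$, and that $g$ extends to a metric of positive scalar curvature on $W$ which is a product near $\Sigma$. Then
\begin{equation}\label{sformula}
s(\Sigma,g)=-\big\langle(\hat A_k+a_kL_k)(W),[W,\partial W]\big\rangle+a_k\sign(W).
\end{equation}
\end{thm}

From now on $G=S^3$ is the group of unit quaternions. In the presence of a $G$ action the extension of $g$ does not have to be constructed.

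\begin{lem}\label{sym}
Let $G$ act effectively on a compact connected spin manifold $W^{4k}$ whose boundary $\Sigma$ is a homotopy sphere. Then \eqref{sformula} holds for every invariant metric $g$ on $\Sigma$ with $\sec(g)>0$.
\end{lem}

\begin{proof}
Extend $g$ to an invariant metric $h$ on $W$ which is a product near the boundary. Let $h_t$ and $g_t$ be the Cheeger deformations. Then $h_t$ is a product near the boundary, it restricts to $g_t$, and $\sec(g_t)>0$ for all $t\geq0$. On a closed manifold with an effective action of a compact connected nonabelian group, some Cheeger deformation of any invariant metric has positive scalar curvature. This is the form of the Lawson--Yau theorem proved in \cite[Theorem 7.1]{CSS}. Applied to the double of $W$, it gives $t$ with $\scal(h_t)>0$. So \eqref{sformula} holds for $g_t$, and $s(\Sigma,g)=s(\Sigma,g_t)$.
\end{proof}

Next we recall star spheres, which go back to \cite{DR,Sp}. Let $V$ be an orthogonal representation of $G$ of dimension $m\geq2$, with unit sphere $S(V)$. Let $\GG_V$ be the group of smooth maps $\alpha:S(V)\to G$ with $\alpha(q\xi)=q\alpha(\xi)q^{-1}$. For such $\alpha$, the map $\xi\mapsto\alpha(\xi)^{-1}\xi$ is an equivariant diffeomorphism, with inverse $\xi\mapsto\alpha(\xi)\xi$.

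The part of $S(\R^{l+1}\oplus V)$ where the $V$ component is nonzero is $\mathring D^{l+1}\times S(V)$. Let $Y\subset\mathring D^{l+1}$ be a compact cooriented hypersurface, and let $\beta:Y\to\GG_V$ be smooth and equal to $1$ near $\partial Y$. Cut the sphere along $Y\times S(V)$ and reglue by
\begin{equation}\label{reglue}
(y,\xi)\mapsto\big(y,\beta(y)(\xi)^{-1}\xi\big).
\end{equation}
The result is a smooth $G$ manifold, and it is unchanged if $(Y,\beta)$ is moved by an isotopy of $\mathring D^{l+1}$. If $Y$ is a disc in the equator of $D^{l+1}$, the result is the star sphere $\Sigma_\beta$, a homotopy sphere of dimension $l+m$. It depends only on $[\beta]\in\pi_l(\GG_V)$. For $l+m\geq7$, the map $[\beta]\mapsto\Sigma_\beta$ is a homomorphism to the group $\Theta_{l+m}$ of homotopy spheres \cite[Lemma 2.1]{G1}. This group is finite \cite{KM}.

We regard the curvature tensor $R$ as a symmetric bilinear form on bivectors, so that the sectional curvature of a unit decomposable bivector $\omega$ is $R(\omega,\omega)$. Suppose the tangent space is split into horizontal and vertical parts. For $\omega=(X+U)\wedge(X'+U')$, with $X,X'$ horizontal and $U,U'$ vertical, we write
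\[
\omega_0=X\wedge X',\qquad\omega_1=X\wedge U'-X'\wedge U,\qquad\omega_2=U\wedge U'.
\]
These are orthogonal and have sum $\omega$. Finally, a doubly warped metric $d\theta^2+a^2g_{S^p}+H^2g_{S^q}$ has diagonal curvature operator. Its eigenvalues on the five types of coordinate planes are
\begin{equation}\label{warped}
-\frac{a''}{a},\qquad-\frac{H''}{H},\qquad\frac{1-a'^2}{a^2},\qquad\frac{1-H'^2}{H^2},\qquad-\frac{a'H'}{aH}.
\end{equation}

\section{Metrics on disc bundles and star spheres}

\subsection{Disc bundles over spheres}
We first turn the paths in Theorem \ref{C} into discs. After reparametrizing we may assume that $g_{z,t}$ is smooth for all $t\in\R$, and independent of $t$ for $t\leq0$ and for $t\geq1$.

\begin{lem}\label{disc}
There are $T>2$, a function $h:[0,T]\to\R$, and a smooth family of metrics $d_z$, $z\in K$, on the disc $D^{m+1}=\{r\leq T\}$ such that:
\begin{enumerate}
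\item $\sec(d_z)>0$, and $r^2$ has positive definite Hessian for $d_z$;
\item near $r=T$ we have $d_z=dr^2+h^2\sigma_z^*g_{S^m}$ and $h=c\sqrt r$, with $0<c<1$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $c,\mu>0$ put
\[
d_z=dr^2+h(r)^2g_{z,\mu\log r}.
\]
Here $h=c\sqrt r$ for $r\geq1$. On $[0,1]$ we continue $h$ with $h''<0$ for $r>0$, so that near $r=0$ it is the warping function of a small round sphere. For $r\leq1$ the metric is rotationally symmetric with $h'>0$, and (1) holds there.

Let $r\geq1$, and let $\kappa>0$ be a lower bound for all $\sec(g_{z,t})$. The constants below are independent of $z,r,c$ and $\mu\leq 1$. The shape operator of the level sets and the radial curvature are
\[
S=\frac1{2r}\big(I+\mu\,g^{-1}\partial_tg\big),\qquad-\partial_rS-S^2=\frac1{4r^2}\big(I+O(\mu)\big).
\]
By the Gauss equation, planes tangent to the level sets have curvature at least $\kappa/h^2-C/r^2$. This is at least $\kappa/2h^2$ if $c$ is small. By the Codazzi equation, the components of $R$ with one radial and three tangential unit vectors are at most $C\mu/rh$. Every plane has an orthonormal basis $X$, $p\,\partial_r+qX'$, with $X,X'$ tangential and orthonormal. For small $\mu$ its curvature is at least
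\[
\frac{p^2}{8r^2}+\frac{\kappa q^2}{2h^2}-\frac{2C\mu|pq|}{rh}>0 .
\]
Also $S>0$ for small $\mu$, so $\Hess r^2=2dr^2+2rS>0$. Take $T=e^{1/\mu}+1$.
\end{proof}

The next lemma is the reason that $\delta$ does not affect $\eta$. It assumes nothing about how fast the fibers vary.

\begin{lem}\label{shrink}
Let $E\to S^j$ be a fiber bundle with compact fibers, equipped with a horizontal distribution and with fiber metrics $d$ of positive sectional curvature. Let $\rho:E\to\R$ be smooth, with positive definite Hessian on each fiber, and let $\ep>0$. For every sufficiently large $M$ there is $\lambda_0>0$ such that the metric
\begin{equation}\label{inner}
a_0^2\,e^{-2M\lambda^2\rho}g_{S^j}\oplus\lambda^2d
\end{equation}
has $\sec>a_0^{-2}-\ep$ whenever $0<\lambda<\lambda_0$ and $a_0\in[\frac12,2]$.
\end{lem}

\begin{proof}
We begin with $M=0$, when the projection is a Riemannian submersion. Take a local orthonormal frame consisting of basic horizontal fields $e_i$ and vertical fields $e_\alpha=\lambda^{-1}F_\alpha$, where $F_\alpha$ is independent of $\lambda$. The brackets $[e_i,e_\alpha]$ and $[e_\alpha,e_\beta]$ are vertical. Hence the structure functions of the frame, and its connection coefficients $\Gamma$, have the following sizes:
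\[
\begin{array}{l|cccc}
\text{number of vertical indices}&0&1&2&3\\ \hline
\text{size}&O(1)&O(\lambda)&O(1)&O(\lambda^{-1})
\end{array}
\]
Those with no vertical index are constant along the fibers. Differentiating by $e_i$ preserves these sizes, and differentiating by $e_\alpha$ multiplies them by $\lambda^{-1}$.

A component of $R$ is a sum of derivatives of the $\Gamma$ and of products of two $\Gamma$ which share a summed index. So it is $O(1)$ if it has at most two vertical indices, and $O(\lambda^{-1})$ if it has three. The O'Neill and Gauss equations give
\[
R(\omega_0,\omega_0)\geq(a_0^{-2}-C\lambda^2)|\omega_0|^2,\qquad R(\omega_2,\omega_2)\geq(\kappa\lambda^{-2}-C)|\omega_2|^2,
\]
where $\kappa>0$ is a lower bound for $\sec(d)$. The remaining terms of $R(\omega,\omega)$ are bounded in absolute value by
\[
C\big(|\omega_0||\omega_1|+|\omega_0||\omega_2|+|\omega_1|^2+\lambda^{-1}|\omega_1||\omega_2|\big).
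\]
Hence there is $C_\ep$, independent of $\lambda$ and $a_0$, such that for small $\lambda$
\begin{equation}\label{Mzero}
R(\omega,\omega)\geq\Big(a_0^{-2}-\frac\ep2\Big)|\omega_0|^2-C_\ep|\omega_1|^2+\frac{\kappa}{2\lambda^2}|\omega_2|^2 .
\end{equation}

Now fix $M>0$ and put $w=M\lambda^2\rho$. From here on the $O$ terms may depend on $M$. An orthonormal frame for \eqref{inner} is $e^we_i$, $e_\alpha$. The structure functions with three vertical indices do not change. Those with one vertical index gain the term $-e_\alpha(w)\delta_{ij}=O(\lambda)$. All other changes are $O(\lambda^2)$, and alter the components of $R$ by $O(\lambda)$. The new term contributes more than $O(\lambda)$ only through its vertical derivatives and its products with the purely vertical $\Gamma$. As for a warped product, these combine to
\[
\big(e_\beta e_\alpha w-(\nabla^{\rm fiber}_{e_\beta}e_\alpha)w\big)\delta_{ij}=M\Hess_d\rho\,(F_\alpha,F_\beta)\,\delta_{ij},
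\]
which is added to $R(e_i\wedge e_\alpha,e_j\wedge e_\beta)$.

Choose $c_0>0$ with $\Hess_d\rho\geq c_0d$. For the metric \eqref{inner}, the right side of \eqref{Mzero} then improves by $Mc_0|\omega_1|^2-O(\lambda)|\omega|^2$. Since $a_0^{-2}\leq4$, the lemma follows once $Mc_0\geq C_\ep+4$ and $\lambda$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $d_z,h,T$ from Lemma \ref{disc} and define
\[
\eta=\frac{h'(T)}2=\frac{h(T)}{4T}.
\]
This number is now fixed. Let $j$, $\delta$ and a small $\ep>0$ be given.

On the outer piece we use
\begin{equation}\label{outer}
d\theta^2+a^2g_{S^j}+H^2g_{S^m},\qquad a=\cos\theta+\zeta(\theta),\quad H=\eta\sin\theta .
\end{equation}
Here $\zeta\geq0$ is smooth and vanishes for $\theta\geq\ep$, with $\zeta'\leq0$ and $\zeta'(0)<0$. The last expression in \eqref{warped} is at least $\cos\theta/a$, and the others are at least $1$ when $\zeta=0$. So if $\zeta$ is small in $C^2$, then \eqref{outer} has $\sec>1-\ep$ for $0<\theta\leq\pi/2$, and $a(0)^{-2}>1-\ep$. We fix such a $\zeta$. The metric is smooth at $\theta=\pi/2$, and for $\theta_0>0$ the region $\{\theta\geq\theta_0\}$ is $D^{j+1}\times S^m$.

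For the inner piece let $E=S^j\times D^{m+1}$, with the metric $d_{\delta(y)}$ on the fiber over $y$. Near $\partial E$ put
\[
\Phi(y,r,x)=(y,r,\sigma_{\delta(y)}(x)).
\]
Using a cutoff function of $r$, choose a horizontal distribution on $E$ which is the product distribution near $r=0$ and its pullback under $\Phi$ near $r=T$. Apply Lemma \ref{shrink} with $\rho=r^2$, and fix $M\geq4$. Near $\partial E$, the map $\Phi$ carries \eqref{inner} to a doubly warped metric with arclength parameter $\lambda r$ and warping functions
\[
a=a_0e^{-M\lambda^2r^2},\qquad H=\lambda h(r).
\]
Define $\theta_0$ by $\eta\sin\theta_0=\lambda h(T)$, and choose $a_0$ so that the two values of $a$ agree. As $\lambda\to0$ we have $\theta_0\to0$ and $a_0\to1+\zeta(0)$. So for small $\lambda$ the inner piece has $\sec>1-2\ep$. Gluing $E$ to $\{\theta\geq\theta_0\}$ by $\Phi$ gives a continuous metric on $\Sigma(\sigma\circ\delta)$.

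At the seam, the derivatives with respect to outward arclength are
\[
\begin{aligned}
H'_{\rm in}&=2\eta,&H'_{\rm out}&=\eta\cos\theta_0,\\
a'_{\rm in}&=-2M\lambda Ta,\qquad&a'_{\rm out}&=-\sin\theta_0+\zeta'(\theta_0).
\end{aligned}
\]
Since $\zeta'(0)<0$, both derivatives jump down when $\lambda$ is small. Smooth $a$ and $H$ by mollifying in a short interval around the seam. Up to arbitrarily small errors, the values are unchanged, the first derivatives lie between their one-sided values, and the second derivatives are at most the larger of their one-sided values. So the first four expressions in \eqref{warped} remain greater than $1-2\ep$. The fifth is, up to a small error, at least
\[
\frac{|a'_{\rm in}|\,H'_{\rm out}}{aH}=\frac{2M\lambda T\,\eta\cos\theta_0}{\lambda h(T)}=\frac M2\cos\theta_0>1 .
\]
We obtain a smooth metric with $\sec>1-2\ep$.

This metric contains the part $\{\theta\geq\ep\}$ of $X_\eta^{j,m}$ isometrically. In both spaces, the complement $N$ of that part projects to $S^j$ with fibers of diameter $O(\ep)$, and horizontal lengths change by a factor $1+o(1)$ as $\ep\to0$. Both spaces also have a $(1+o(1))$-Lipschitz map to the hemisphere $d\theta^2+\cos^2\theta\,g_{S^j}$, which forgets $S^m$ and sends $N$ to $\{\theta=\ep\}$. Hence in both spaces the distance between two points of $N$ is within $o(1)$ of the distance between their images in $S^j$. Cutting a minimizing curve at its first and last points in $N$, we see that the Gromov--Hausdorff distance tends to $0$ with $\ep$.

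Finally, multiply the metric by $1-2\ep$ to get $\sec>1$. The volume of the rescaled part $\{\theta\geq\ep\}$ tends to $\eta^m\vol(S^{j+m+1})$, which gives the volume bound for small $\ep$. Every step is invariant under a group as in the statement.
\end{proof}

\subsection{Star spheres}
Let $V$ be as in Section 1 and write $S^m=S(V\oplus\R)$. Let $\beta:K\times[0,1]\to\GG_V$ be smooth and equal to $1$ near $K\times\{0,1\}$. Identify $[0,1]$ with an interval of latitudes of $S^m$. Then $\beta(z,\cdot)$, extended by $1$, defines a smooth map $\alpha_z:S^m\to G$ with $\alpha_z(qx)=q\alpha_z(x)q^{-1}$. We put
\[
\sigma_z(x)=\alpha_z(x)^{-1}x .
\]

\begin{thm}\label{twist}
For a suitable interval of latitudes, there is a smooth family of $G$ invariant metrics $g_{z,t}$ on $S^m$ with $\sec>0$, such that $g_{z,0}=g_{S^m}$ and $g_{z,1}=\sigma_z^*g_{S^m}$.
\end{thm}

\begin{proof}
We use a metric $g_\phi=dr^2+\phi(r)^2g_{S(V)}$ on $S^m$, where $r\in[0,L]$ is a multiple of the polar angle. On the cap $\Omega=\{r\geq L-1\}$ we require $\phi=\sin(L-r)$, and we take $L-r$ as the parameter in $[0,1]$. The cap and the maps $\alpha_z$ on it do not depend on $L$ or on the rest of $\phi$, which are chosen later.

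On $S^m\times G$ consider the metrics
\begin{equation}\label{upstairs}
g_\phi+f(r)^2|du+Au|^2,\qquad f=\ep\big(1+\ep^2\psi(r)\big),\quad A=t\,\alpha_z^{-1}d\alpha_z,\quad t\in[0,1].
\end{equation}
The free action $q(x,u)=(qx,qu)$ is isometric, and $(x,u)\mapsto u^{-1}x$ identifies the quotient with $S^m$. Right multiplication on $u$ is also isometric, so the quotient metrics are $G$ invariant. Let $g_*$ be the quotient metric for $t=0$. The map $(x,u)\mapsto(x,\alpha_z(x)u)$ is an equivariant isometry from the metric with $t=1$ to the metric with $t=0$, and it induces $\sigma_z$. So the quotient metrics join $g_*$ to $\sigma_z^*g_*$. We choose $\phi,\psi,\ep$ so that they have positive curvature, and so that $g_*$ can be joined to $g_{S^m}$.

\emph{The cap.} On $\Omega$ we take $\psi=\Lambda\cos(L-r)+\mathrm{const}$, so that $\Hess\psi\leq-\frac\Lambda2g_\phi$. The projection $\Omega\times G\to\Omega$ is a Riemannian submersion. Its fibers are umbilic round spheres of radius $f$, with mean curvature vector $-\nabla\log f=O(\ep^2)$. Let $F$ be the curvature form of $A$. Up to sign, the integrability tensor sends $X,X'$ to the Killing field $\frac12F(X,X')u$ of the fiber, whose length is $O(\ep)$. O'Neill's equations \cite[9.28]{B} give
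\begin{align*}
R(\omega_0,\omega_0)&\geq(1-C\ep^2)|\omega_0|^2,&|R(\omega_0,\omega_1)|&\leq C\ep|\omega_0||\omega_1|,\\
R(\omega_2,\omega_2)&\geq\tfrac12\ep^{-2}|\omega_2|^2,&|R(\omega_0,\omega_2)|&\leq C|\omega_0||\omega_2|,\\
R(\omega_1,\omega_1)&\geq(\tfrac\Lambda2-C)\ep^2|\omega_1|^2-C|\omega_0||\omega_2|,&|R(\omega_1,\omega_2)|&\leq C\ep^2|\omega_1||\omega_2|.
\end{align*}
Here $C$ depends only on a bound for $F$ and its covariant derivative, provided $\ep$ is small in terms of $\psi$. In particular $C$ is uniform in $z$ and $t$. The estimate for $R(\omega_1,\omega_1)$ collects three kinds of terms. The first is $-\Hess f/f$. The second is quadratic in the integrability tensor, and is $O(\ep^2)$. The third comes from differentiating $F(X,X')u$ along the fiber. It is skew in $X,X'$ and in $U,U'$, and so is bounded by $C|\omega_0||\omega_2|$.

We now fix $\Lambda$ large in terms of $C$. For small $\ep$, the estimates show that \eqref{upstairs} has $\sec>0$ over $\Omega$. The same then holds for the quotient.

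\emph{The complement of the cap.} Here $A=0$. We treat the case $A=0$ on all of $S^m$, where \eqref{upstairs} is doubly warped. Let $J_\xi:\im\HH\to T_\xi S(V)$ be the infinitesimal action, and choose $\ell\geq\sup\|J_\xi\|$. In orthonormal components, the vectors orthogonal to the orbits of the free action are those of the form
\[
\big(p,\ X,\ -(\phi/f)J_\xi^*X\big)\in\R\partial_r\oplus T_\xi S(V)\oplus\im\HH .
\]
For two such vectors put $Z=pX'-p'X$. We have
\[
|J_\xi^*Z|\leq\ell|Z|,\qquad|X\otimes J_\xi^*X'-X'\otimes J_\xi^*X|^2\leq2\ell^2|X\wedge X'|^2 .
\]
Write $y_+=\max(y,0)$. If $|f'|\leq1$, then \eqref{warped} shows that the wedge product $\omega$ of the two vectors satisfies
\[
R(\omega,\omega)\geq\Big(-\frac{\phi''}\phi-\frac{\ell^2\phi^2(f'')_+}{f^3}\Big)|Z|^2+\Big(\frac{1-\phi'^2}{\phi^2}-\frac{2\ell^2\phi\,(f'\phi')_+}{f^3}\Big)|X\wedge X'|^2 .
\]
Suppose that $\psi\geq0$ and that $\ep$ is small. By the O'Neill formula, the quotient has $\sec>0$ for $0<r<L$ provided that
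\begin{equation}\label{two}
-\phi''>\ell^2\phi^3(\psi'')_+\qquad\text{and}\qquad1-\phi'^2>2\ell^2\phi^3(\psi'\phi')_+ .
\end{equation}
At the two poles it is enough that $g_\phi$ has positive curvature.

Choose $\tau>0$ with $1-4\tau^2>4\ell^2\Lambda\tau$. Let $\chi:[-1,1]\to[0,1]$ be smooth on $(-1,1]$, equal to $\sqrt{1-y^2}$ for $y\leq-\frac12$, nondecreasing on $[-1,\tau]$, and zero on $[2\tau,1]$. Choose $r_0\in(0,\frac12)$ with $\ell^2\Lambda r_0^3\sup_{[\tau,2\tau]}|\chi'|<1$. Let $\phi=r_0\sin(r/r_0)$ until its slope has dropped to $\tau$. Continue it with $\phi''<0$ and $\phi\leq1$ until it joins $\sin(L-r)$ at $r=L-1$, for a suitable $L$. Define
\[
\psi(0)=0,\qquad\psi'=\Lambda\chi(\phi').
\]
Then $\psi\geq0$, it vanishes near $r=0$, and it has the required form on $\Omega$. The function $\psi''=\Lambda\chi'(\phi')\phi''$ can be positive only where $\tau\leq\phi'\leq2\tau$, and there $\phi\leq r_0$. This gives the first inequality in \eqref{two}. The product $\psi'\phi'$ can be positive only where $0<\phi'<2\tau$, and there it is at most $2\Lambda\tau$. This gives the second. We now fix $\ep$ small.

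\emph{The path to the round metric.} Let $A=0$. The inequalities \eqref{two} persist as $\psi$ is scaled down to $0$. The resulting quotient is a Cheeger deformation of $g_\phi$, and letting $f^{-2}$ decrease to $0$ joins it to $g_\phi$ through positive curvature. Next interpolate linearly from $\phi$ to $(L/\pi)\sin(\pi r/L)$, and rescale. This gives a path of invariant metrics with $\sec>0$ between $g_{S^m}$ and $g_*$.

Follow this path from $g_{S^m}$ to $g_*$, then the quotients of \eqref{upstairs} to $\sigma_z^*g_*$, and then the pullback of the first path under $\sigma_z$, in reverse. Making each piece stationary near its ends gives the family $g_{z,t}$.
\end{proof}

We write $SK$ and $S\delta$ for suspensions.

\begin{cor}\label{star}
Let $K$ be a finite complex and $\beta:SK\to\GG_V$ a based map. There is $\eta>0$ with the following property. For every $j\geq1$ and every based map $\delta:S^j\to K$, the star sphere of $[\beta\circ S\delta]\in\pi_{j+1}(\GG_V)$ has $G$ invariant metrics with $\sec>1$ and $\vol\geq\frac12\eta^m\vol(S^{j+m+1})$ which converge to $X^{j,m}_\eta$.
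\end{cor}

\begin{proof}
Replace $K$ by a homotopy equivalent compact manifold with boundary. After a homotopy, $\beta$ is a smooth map on $K\times[0,1]$ which equals $1$ near $K\times\{0,1\}$, and $\delta$ is smooth. Theorems \ref{twist} and \ref{C} give $\eta$ and the metrics on $\Sigma(\sigma\circ\delta)$.

This manifold is obtained from $S(\R^{j+1}\oplus\R\oplus V)$ by the regluing \eqref{reglue}, with the map $\beta\circ(\delta\times\mathrm{id})$, along a cylinder $Y=S^j\times[0,1]\subset\R^{j+1}\times\R$. The cylinder is generated by rotating an arc in a half disc. Turning the arc gives an isotopy from $Y$ to an annulus in the equator. So $\Sigma(\sigma\circ\delta)$ is equivariantly diffeomorphic to the star sphere of $[\beta\circ S\delta]$.
\end{proof}

\section{Star spheres of dimension $4k-1$}

This section contains the proof of Theorem \ref{A}. Let $k\geq3$ and $b=k-1$, and let $G$ act on $V=\HH^b$ by left multiplication. Then $\GG_V$ is the gauge group of the Hopf bundle $S(V)\to B=\HH P^{b-1}$.

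Evaluation at a point is a fibration $\GG_V\to G$. The cells of $B$ filter its fiber by fibrations with fibers $\Omega^{4i}S^3$, $1\leq i<b$, so the homotopy groups of the fiber are finite. Hence there is $\beta:S^3=SS^2\to\GG_V$ whose evaluation has degree $d\neq0$. Let $\Sigma_N$ be the star sphere of $N[\beta]$. We apply Corollary \ref{star} with $K=S^2$ and with $\delta$ of degree $N$. It shows that every $\Sigma_N$ has invariant metrics with $\sec>1$ and
\begin{equation}\label{v}
\vol\geq v:=\tfrac12\eta^{4b}\vol(S^{4k-1})
\end{equation}
which converge to $X_\eta^{2,4b}$. The number $\eta$ is independent of $N$.

Define $c_i$ and $l_i$ by
\[
\frac{y\sqrt{1-y^2}}{\arcsin y}=1-\sum_{i\geq1}c_iy^{2i},\qquad\frac{y}{(1-y^2)\arctan y}=\sum_{i\geq0}l_iy^{2i}.
\]

\begin{lem}\label{scomp}
Every $G$ invariant metric $g$ on $\Sigma_N$ with $\sec(g)>0$ satisfies
\[
|s(\Sigma_N,g)|=|Nd|\cdot\big|4^{-k}c_k-a_kl_k\big| .
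\]
\end{lem}

\begin{proof}
Write $S^4=D^4\cup D^4_\infty$. Performing the regluing \eqref{reglue} on $S^4\times S(V)$, inside $D^4\times S(V)$, gives a principal $G$ bundle $Q\to S^4\times B$. It is the Hopf bundle on $\{\mathrm{pt}\}\times B$, and it has Euler number $\pm Nd$ on $S^4\times\{\mathrm{pt}\}$. The sphere $\Sigma_N$ is obtained from $Q$ by replacing $D^4_\infty\times S(V)$ with $S^3\times D(V)$.

Let $\mathcal L=\HH\times_GQ$ be the associated 4-plane bundle, with $G$ acting by left multiplication on $\HH$. Its sphere bundle is $Q$. So $\Sigma_N$ is the equivariant boundary of
\[
W=D(\mathcal L)\cup_{D^4_\infty\times S(V)}\big(D^4_\infty\times D(V)\big).
\]
The manifold $W$ contains $S^4\times B$ with normal bundle $\mathcal L$, and it contains $\{\infty\}\times\HH P^b$ with trivial normal bundle. It deformation retracts onto their union. Thus $W$ is 3-connected, hence spin, and
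\[
H^*(W;\Z)=\Z[x,\varsigma]/(\varsigma^2,\ x^b\varsigma,\ x^{b+1}).
\]
Here $\varsigma$ generates $H^4(S^4)$, and $x$ is the generator of $H^4(B)$ for which the Hopf 4-plane bundle has total Pontryagin class $(1+x)^2$. Then $p(\HH P^i)=(1+x)^{2i+2}/(1+4x)$. Also $p(\mathcal L)=(1+u)^2$, where $u=x+\nu\varsigma$ is the Euler class of $\mathcal L$ up to sign and $\nu=\pm Nd$. A class on $W$ is determined by its restrictions to the two submanifolds, so
\begin{equation}\label{pont}
p(W)=\frac{(1+x)^{2b}(1+u)^2}{1+4x}.
\end{equation}

Lift $x$ and $\varsigma$ to $H^4(W,\partial W)$, and write $\langle\,\cdot\,\rangle$ for evaluation on $[W,\partial W]$. The zero section is Poincar\'e dual to $\pm u$. With a suitable orientation we therefore have $\langle ux^{b-1}\varsigma\rangle=1$ and $\langle ux^b\rangle=0$. That is,
\[
\langle x^b\varsigma\rangle=1,\qquad\langle x^{b+1}\rangle=-\nu .
\]
The middle cohomology vanishes if $k$ is odd. If $k$ is even it has rank two, and $x^{k/2-1}\varsigma$ has square zero. In both cases $\sign(W)=0$.

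Since $p_k$ cancels in $\hat A_k+a_kL_k$, we may evaluate each summand using the value of $p_k$ given formally by \eqref{pont}. Let $F$ be the characteristic power series of a multiplicative sequence, and put $w=x/F(x)^2$. From $F(u)^2=F(x)^2+2\nu\varsigma F(x)F'(x)$ we get
\begin{align*}
\Big\langle\frac{F(x)^{2b}F(u)^2}{F(4x)}\Big\rangle
&=\nu\operatorname*{Res}_{x=0}\frac1{F(4x)}\Big(\frac{2F^{2b+1}F'}{x^{b+1}}-\frac{F^{2b+2}}{x^{b+2}}\Big)dx\\
&=-\nu\operatorname*{Res}_{w=0}\frac{dw}{w^{k+1}F(4x)} .
\end{align*}
This is $-\nu$ times the coefficient of $w^k$ in $1/F(4x)$.

Put $x=z^2$. For $\hat A$ we have $w=4\sinh^2(z/2)$ and $1/F(4x)=\sinh z/z$. Substituting $w=-4y^2$ turns the latter into $y\sqrt{1-y^2}/\arcsin y$, so the coefficient is $-(-4)^{-k}c_k$. For $L$ we have $w=\tanh^2z$ and $1/F(4x)=\tanh(2z)/2z$. Substituting $w=-y^2$ turns the latter into $y/((1-y^2)\arctan y)$, so the coefficient is $(-1)^kl_k$. Lemma \ref{sym} now gives
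\[
s(\Sigma_N,g)=(-1)^{k+1}\nu\,(4^{-k}c_k-a_kl_k).\qedhere
\]
\end{proof}

The next lemma also follows from the 2-adic computations in \cite{G1}. We give a short proof using an identity of Kaluza \cite{K}.

\begin{lem}\label{nonzero}
For all $k\geq3$ we have $4^{-k}c_k>a_kl_k$.
\end{lem}

\begin{proof}
Let $d_0=1,d_1,d_2,\dots$ be positive numbers whose ratios $q_i=d_i/d_{i-1}$ increase, and write $1/\sum d_iy^{2i}=1-\sum_{i\geq1}\gamma_iy^{2i}$. Then $d_n=\sum_{i=1}^n\gamma_id_{n-i}$ for $n\geq1$. Subtracting $q_n$ times the same identity for $n-1$ gives
\begin{equation}\label{kal}
\gamma_1=d_1,\qquad\gamma_n=\sum_{i=1}^{n-1}\gamma_i\,d_{n-1-i}\,(q_n-q_{n-i})\quad(n\geq2).
\end{equation}
In particular all $\gamma_n$ are positive.

First take $d_i=1/(2i+1)$, so that $1-\sum\gamma_iy^{2i}=y/\operatorname{artanh}y$. This function is positive on $(0,1)$, so $\sum\gamma_i\leq1$. Therefore $l_k=1-\sum_{i\leq k}(-1)^i\gamma_i\leq2$, and it suffices to prove
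\begin{equation}\label{goal}
c_k>2\cdot4^ka_k=\frac1{2^{2k-1}-1}.
\end{equation}
Now take $\sum d_iy^{2i}=\arcsin y/(y\sqrt{1-y^2})$, for which $q_i=2i/(2i+1)$ and $\gamma_i=c_i$. By \eqref{kal} we have $c_1=\frac23$, $c_2=\frac4{45}$ and $c_3=\frac8{189}$, and in general $c_k\geq(q_k-\frac23)c_{k-1}$. Hence
\[
c_3=\frac8{189}>\frac1{31},\qquad c_4\geq\frac{16}{1701}>\frac1{127},\qquad c_5\geq\frac{128}{56133}>\frac1{511}.
\]
For $k\geq6$ we have $q_k-\frac23\geq\frac{10}{39}>\frac14$, while the right side of \eqref{goal} is divided by more than $4$ at each step. So \eqref{goal} follows by induction.
\end{proof}

Let $N_i=i\,|\Theta_{4k-1}|$. Then $\Sigma_{N_i}$ is diffeomorphic to $S^{4k-1}$. Choose on it an invariant metric $g_i$ with $\sec>1$ which satisfies \eqref{v} and lies within $1/i$ of $X^{2,4b}_\eta$. By Lemmas \ref{scomp} and \ref{nonzero}, the numbers $|s(\Sigma_{N_i},g_i)|$ are pairwise distinct. Theorem \ref{A} now follows from Theorem \ref{ks}.

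\begin{rem}\label{rems}
(a) The curvature of the $g_i$ cannot be bounded above. Suppose a family of metrics has $1\leq\sec\leq\Lambda$ and $\vol\geq v$. The Ricci flow, run for a uniform time, deforms it into a family with $\scal\geq n(n-1)$ which is precompact in the smooth topology modulo diffeomorphisms. Such a family meets only finitely many components of $\MM_{\scal>0}$.

(b) Replacing $N_i$ by $N+N_i$ proves Theorem \ref{A} for each homotopy sphere $\Sigma_N$. For $k=3$ the formula reads $|s|=|Nd|/2976$, in agreement with the Eells--Kuiper invariant $\pm Nd/5952$ found in \cite{G1}.

(c) For $k=2$ we have $4^{-2}c_2=a_2l_2=1/180$, so this family gives nothing in dimension 7. The twisting of \cite{HLY} corresponds to $V=\R^3\oplus\R^3$ and $j=0$, which leaves no direction along which to repeat it.
\end{rem}

\section{Star spheres of dimension $40+144t$}

We now prove Theorem \ref{B} and the corollary. Let $V=\HH\oplus\im\HH$, where $G$ acts by left multiplication on the first summand and by conjugation on the second. Thus $m=7$.

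Let $V(1)$ be the Smith--Toda complex at the prime 3, which has cells in dimensions $0,1,5,6$. For large $i$ let $P^i$ be the finite complex which realizes its $i$-th suspension. The construction in \cite{G2} uses a stable class $v_2\in\pi_{16}V(1)$ and a stable self-map $\mathbf v$ of $V(1)$ of degree $144$. By the Freudenthal suspension theorem, for $i\geq160$ these are represented by maps
\[
v_2:S^{i+16}\to P^i,\qquad\mathbf v:P^{i+144}\to P^i,
\]
which are unique up to homotopy. Indeed $P^i$ is $(i-1)$-connected, and both domains have dimension at most $i+150\leq2i-2$. For $t\geq1$ we obtain a composite
\[
\gamma_t=\mathbf v^{t-1}\circ v_2:S^{33+144t}\to P^{161}.
\]
In our notation, Theorem A of \cite{G2} is proved in the following form. See Corollary 2.8, Theorems 3.3 and 4.3, and Lemma 8.2 there.

\begin{thm}[\cite{G2}]\label{skip}
There are maps $\beta_0:S^{23}\to\GG_V$ and $f:P^{161}\to S^{23}$ such that for every $t\geq1$ the star sphere of
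\[
[\beta_0\circ f\circ\gamma_t]\in\pi_{33+144t}(\GG_V)
\]
is an exotic sphere of dimension $40+144t$.
\end{thm}

The map $f$ is constructed there after localizing at 3. This makes no difference, since the reduced homology of $P^{161}$ is a finite 3-group.

Let $n=40+144t$. The maps $v_2$ and $\mathbf v$ already exist for $i=160$, so $\gamma_t$ is the suspension of a map
\[
\delta_t:S^{n-8}\to P^{160}.
\]
Apply Corollary \ref{star} to $K=P^{160}$ and $\beta=\beta_0\circ f$. Neither depends on $t$, so we get a single $\eta>0$. The exotic sphere of Theorem \ref{skip} is the star sphere of $[\beta\circ S\delta_t]$. It therefore has metrics with $\sec>1$ and $\vol\geq\frac12\eta^7\vol(S^n)$ which converge to $X_\eta^{n-8,7}$. This proves Theorem \ref{B}, with $v=\frac12\eta^7$.

The singular set of $X_\eta^{n-8,7}$ is an isometrically embedded unit sphere $S^{n-8}$. A regular simplex inscribed in it has $n-6$ vertices, at pairwise distance $\arccos(-1/(n-7))>\pi/2$. Any metric close enough to the limit therefore has $n-6$ points at pairwise distances greater than $\pi/2$. This proves the corollary.

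\end{document}
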